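\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\frob}{\mathfrak{m}^{[p]}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}

\title{Schoenberg's Billiard Conjecture via Residues in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Schoenberg's conjecture on multidimensional billiard motions: a $k$-flat in general position, reflected in the facets of the unit $n$-cube, comes arbitrarily close to the concentric cube of side $1-k/n$. More generally, it comes arbitrarily close to every product of nonempty compact subsets of $[0,1]$ whose measures add up to at least $n-k$. We deduce this from a Cauchy--Davenport theorem for systems of linear equations, valid for every prime $p$: a maximum distance separable code of codimension $r$ in $\F_p^n$ meets every nonempty product $A_1\times\cdots\times A_n$ with $\sum(\#A_j-1)\ge pr-1$. The proof uses the Euler--Jacobi formula over $\F_p$ and an exchange argument for residues of products of linear forms. As consequences, we show that a lattice zonotope with $n$ generators in general position in $\Z^r$ has covering radius at most $r/n$, and we obtain a covering theorem for periodic families of planks.
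\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Wu and Yang \cite{WuYang} recently proved the weighted permanent conjecture, which guarantees that a product of powers of linear forms contains a monomial with prescribed bounds on its exponents. Their main device is to exchange one linear factor for another modulo exact differential forms. The argument requires characteristic zero, and the theorem itself fails in every positive characteristic.

In this article we show that, for linear forms in general position, an exchange argument of this kind works in every positive characteristic. This gives an addition theorem over $\F_p$ for several linear equations at once. Letting $p$ tend to infinity, we settle a conjecture of Schoenberg \cite{SchoenbergIII} on the multidimensional version of the billiard motions of K\"onig and Sz\"ucs \cite{KonigSzucs}.

\medskip

We first fix the terminology. Throughout, $p$ is a prime, $1\le k\le n$ are integers, and $[n]=\{1,\ldots,n\}$. The cardinality of a finite set $A$ is $\#A$. We write $\T=\R/\Z$, and $\lambda$ stands both for Lebesgue measure on $[0,1]$ and for the Haar probability measure of a compact group.

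A list of at least $k$ elements of a $k$-dimensional vector space is \emph{in general position} if any $k$ of them are linearly independent. We apply this term in particular to linear forms $L_1,\ldots,L_n$ in $k$ variables. Over a finite field, it means that the image of $(L_1,\ldots,L_n)$ is a maximum distance separable code of dimension $k$.

A $k$-flat
\begin{equation}\label{eq:flat}
F=\{(L_1(u)+y_1,\ldots,L_n(u)+y_n): u\in\R^k\}\subset\R^n
\end{equation}
is in general position if the real linear forms $L_1,\ldots,L_n$ are. Let $\varphi(t)=\dist(t,2\Z)$ for $t\in\R$. Applying $\varphi$ to each coordinate folds $\R^n$ onto the unit cube. The image
\[
\Pi(F)=\{(\varphi(x_1),\ldots,\varphi(x_n)): x\in F\}\subset[0,1]^n
\]
is the \emph{billiard motion} generated by $F$. For $k=1$, it is the path of a billiard ball in the cube.

Schoenberg asked how far such a motion can stay from the centre of the cube. Let $\rho_{k,n}$ be the supremum of those $\rho\ge0$ for which some $k$-flat $F$ in general position satisfies
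\[
\Pi(F)\cap\bigl(\tfrac12-\rho,\tfrac12+\rho\bigr)^n=\emptyset .
\]
His conjecture \cite{SchoenbergIII} predicts that
\begin{equation}\label{eq:schoenberg}
\rho_{k,n}\le\frac12-\frac{k}{2n}\qquad(1\le k\le n-1).
\end{equation}
He proved this for $k=1$ and for $k=n-1$, where equality holds \cite{SchoenbergII,SchoenbergIII}. Henze and Malikiosis \cite{HenzeMalikiosis} recast problems of this type in terms of covering radii of lattice zonotopes. In that language, \eqref{eq:schoenberg} says that a zonotope with $n$ generators in general position in $\Z^r$ has covering radius at most $r/n$, where $r=n-k$. Their approach through the flatness theorem gives a bound of order $r\log(r+1)/(n-r+1)$. To our knowledge, \eqref{eq:schoenberg} has remained open in general for $2\le k\le n-2$.

Our first main result proves \eqref{eq:schoenberg} in a stronger form. The target need not be centred, its sides may differ, and they need not be intervals.

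\begin{theorem}[Billiard Theorem]\label{thm:billiard}
Let $F\subset\R^n$ be a $k$-flat in general position, and let $C_1,\ldots,C_n\subset[0,1]$ be nonempty compact sets with
\[
\sum_{j=1}^n\lambda(C_j)\ge n-k .
\]
Then the closure of $\Pi(F)$ meets $C_1\times\cdots\times C_n$.
\end{theorem}

Theorem~\ref{thm:billiard} is proved in Section~\ref{section:billiard} as a limiting case of the following finite statement, in which neither $p$ nor the sets are subject to any further restriction.

\begin{theorem}[Cauchy--Davenport theorem for forms in general position]\label{thm:CD}
Let $L_1,\ldots,L_n$ be linear forms on $\F_p^k$ in general position, and let $A_1,\ldots,A_n\subset\F_p$ be nonempty sets with
\begin{equation}\label{eq:CD}
\sum_{j=1}^n(\#A_j-1)\ge p(n-k)-1 .
\end{equation}
Then there exists $x\in\F_p^k$ such that $L_j(x)\in A_j$ for every $j\in[n]$.
\end{theorem}

For $n-k=1$, this is the part of the Cauchy--Davenport theorem that says when a sumset is the whole of $\F_p$. For $n-k=2$, it contains Peng's theorem \cite{Peng} on subset sums of $2p-1$ vectors in $\F_p^2$. The bound \eqref{eq:CD} is sharp in both of these codimensions (for odd $p$ in the second), and in no codimension can its right-hand side be lowered below $(p-1)(n-k)$; see Section~\ref{section:consequences}. A different extension of the Cauchy--Davenport theorem to linear maps, concerning the size of the image of a product set, is due to Herdade, Kim and Kopparty \cite{HKK}. Keevash's recent proof of the Additive Basis Conjecture \cite{Keevash} treats subset sums with no general position hypothesis. It uses $2(p-1)r$ vectors in dimension $r$, about twice the number that corresponds to \eqref{eq:CD}.

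\medskip

Behind Theorem~\ref{thm:CD} lies a statement about polynomials. For a field $K$ of characteristic $p$, let $\frob$ denote the ideal $(x_1^p,\ldots,x_k^p)$ of $K[x_1,\ldots,x_k]$.

\begin{theorem}[Nonvanishing Theorem]\label{thm:nonvanishing}
Let $K$ be a field of characteristic $p$, and let $L_1,\ldots,L_n$ be linear forms on $K^k$ in general position. If $a_1,\ldots,a_n\in\{0,\ldots,p-1\}$ satisfy
\begin{equation}\label{eq:exponents}
\sum_{j=1}^n(a_j+1)\le pk+1,
\end{equation}
then $L_1^{a_1}\cdots L_n^{a_n}\notin\frob$.
\end{theorem}

The step from Theorem~\ref{thm:nonvanishing} to Theorem~\ref{thm:CD} is the polynomial method of Alon and Tarsi \cite{AlonTarsi}. The plan of exchanging factors one at a time, and the cost of one extra unit per form in \eqref{eq:exponents}, follow the characteristic zero work of Wu and Yang \cite{WuYang}. The relations that we use for the exchange are analogues of the contiguity relations for hypergeometric integrals \cite{AomotoKita}. The point here is that, in general position, they only require division by integers between $1$ and $p-1$.

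Section~\ref{section:extensions} extends the results to $k$-wise independent forms and to compact connected abelian groups. In Section~\ref{section:consequences}, we derive \eqref{eq:schoenberg} and give applications to zonotopes, periodic planks, sumsets and permanents.

\section{Residues in positive characteristic}\label{section:residues}

In this section and the next, $K$ is a field of characteristic $p$. For $f\in K[x_1,\ldots,x_k]$, we define $\Res(f)$ to be the coefficient of $(x_1\cdots x_k)^{p-1}$ in $f$. This is the Grothendieck residue at the origin of the form
\[
\frac{f\,dx_1\wedge\cdots\wedge dx_k}{x_1^p\cdots x_k^p}.
\]
The functional $\Res$ is linear and vanishes on $\frob$. Its use as a substitute for a hypergeometric integral is well established; see Schechtman and Varchenko \cite{SchechtmanVarchenko}. We need three standard properties, whose short proofs we include. For $v\in K^k$, let $\partial_v$ denote the derivative in the direction $v$.

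\begin{lemma}\label{lemma:exact}
For every polynomial $f$ and every $v\in K^k$, we have $\Res(\partial_vf)=0$.
\end{lemma}

\begin{proof}
The coefficient of $(x_1\cdots x_k)^{p-1}$ in $\partial f/\partial x_i$ is $p$ times the coefficient of $x_i(x_1\cdots x_k)^{p-1}$ in $f$.
\end{proof}

\begin{lemma}\label{lemma:basis}
If $\ell_1,\ldots,\ell_k$ are linearly independent linear forms on $K^k$, then
\[
\Res\bigl((\ell_1\cdots\ell_k)^{p-1}\bigr)\ne0 .
\]
\end{lemma}

\begin{proof}
Each $x_i$ is a linear combination of $\ell_1,\ldots,\ell_k$. Since the $p$th power map is additive, it follows that $\frob\subset(\ell_1^p,\ldots,\ell_k^p)$. Using $\ell_1,\ldots,\ell_k$ as coordinates, we see that $(\ell_1\cdots\ell_k)^{p-1}$ is not in the latter ideal, hence not in $\frob$. It therefore contains a monomial in $x_1,\ldots,x_k$ with all exponents at most $p-1$. The only such monomial of degree $(p-1)k$ is $(x_1\cdots x_k)^{p-1}$.
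\end{proof}

The third property is the Euler--Jacobi formula for the polynomial mapping $(x_1^p-x_1,\ldots,x_k^p-x_k)$, whose zero set is $\F_p^k$ and whose Jacobian is $(-1)^k$.

\begin{proposition}\label{prop:EJ}
If $\deg f\le(p-1)k$, then
\[
\sum_{x\in\F_p^k}f(x)=(-1)^k\Res(f).
\]
\end{proposition}

\begin{proof}
It suffices to consider monomials. With the convention $0^0=1$, the sum $\sum_{t\in\F_p}t^s$ equals $0$ for $0\le s<p-1$, and $-1$ for $s=p-1$. Apart from $(x_1\cdots x_k)^{p-1}$, every monomial of degree at most $(p-1)k$ has an exponent smaller than $p-1$.
\end{proof}

\section{Weights and the exchange of linear forms}\label{section:weights}

Fix linear forms $L_1,\ldots,L_n$ on $K^k$ in general position. For $\alpha\in\Z_{\ge0}^n$, write $L^\alpha=\prod_jL_j^{\alpha_j}$. Let $e_1,\ldots,e_n$ be the standard basis of $\Z^n$, and set $\one_B=\sum_{j\in B}e_j$ for $B\subset[n]$.

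By a \emph{weight} we mean a vector $b\in\Z^n$ with
\[
0\le b_j\le p\quad\text{for every }j\in[n],\qquad\sum_jb_j=pk .
\]
Its support $\supp b=\{j: b_j>0\}$ has at least $k$ elements. For each $k$-element set $B\subset\supp b$, the polynomial $L^{b-\one_B}$ is homogeneous of degree $(p-1)k$. We call the weight $b$ \emph{null} if
\begin{equation}\label{eq:null}
\Res\bigl(L^{b-\one_B}\bigr)=0
\end{equation}
for every $k$-element set $B\subset\supp b$. The goal of this section is the following statement.

\begin{proposition}\label{prop:nonull}
No weight is null.
\end{proposition}

We first show that one index may be ignored when checking \eqref{eq:null}.

\begin{lemma}\label{lemma:ignore}
Let $b$ be a weight, and let $g\in[n]$ satisfy $b_g<p$. If \eqref{eq:null} holds for every $k$-element set $B\subset(\supp b)\setminus\{g\}$, then $b$ is null.
\end{lemma}

\begin{proof}
Let $B\subset\supp b$ be a $k$-element set containing $g$. Then $1\le b_g\le p-1$. Put $I=B\setminus\{g\}$. Since the forms indexed by $B$ are independent, there exists $v\in K^k$ with $L_g(v)=1$ and $L_i(v)=0$ for every $i\in I$. The factors indexed by $I$ are constant in the direction $v$, so the product rule gives
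\[
\partial_vL^{b-\one_I}=\sum_{j\in(\supp b)\setminus I}b_j\,L_j(v)\,L^{b-\one_{I\cup\{j\}}} .
\]
Apply $\Res$ to both sides. The left-hand side gives $0$ by Lemma~\ref{lemma:exact}. For $j\ne g$, the set $I\cup\{j\}$ is a $k$-element subset of $(\supp b)\setminus\{g\}$, so the corresponding term gives $0$ by assumption. What remains is
\[
b_g\Res\bigl(L^{b-\one_B}\bigr)=0 .
\]
As $b_g\ne0$ in $K$, this proves \eqref{eq:null} for $B$.
\end{proof}

Next, we move one unit of weight from one form to another.

\begin{lemma}\label{lemma:exchange}
Let $b$ be a null weight, and let $g,h\in\supp b$ be distinct indices with $b_h<p$. Then $b'=b-e_g+e_h$ is a null weight.
\end{lemma}

\begin{proof}
Clearly $b'$ is a weight, $\supp b'\subset\supp b$, and $b'_g<p$. By Lemma~\ref{lemma:ignore}, it suffices to prove that $\Res(L^{b'-\one_B})=0$ for every $k$-element set $B\subset(\supp b')\setminus\{g\}$.

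Fix such a set, and let $\alpha=b-e_g-\one_B$. Since $g\notin B$ and $B\cup\{g\}\subset\supp b$, all coordinates of $\alpha$ are nonnegative. By general position, the forms indexed by $B$ are a basis of the space of linear forms. Hence $L_h=\sum_{i\in B}t_iL_i$ with some $t_i\in K$, and
\[
L^{b'-\one_B}=L_hL^\alpha=\sum_{i\in B}t_i\,L^{\alpha+e_i}=\sum_{i\in B}t_i\,L^{b-\one_{B_i}},
\]
where $B_i=(B\setminus\{i\})\cup\{g\}$. Each $B_i$ is a $k$-element subset of $\supp b$. Since $b$ is null, every term on the right has residue $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonull}]
Suppose that null weights exist, and choose one, say $b$, that maximizes $\sum_jb_j^2$. If there were distinct indices $g,h$ with $0<b_g\le b_h<p$, then $b-e_g+e_h$ would be null by Lemma~\ref{lemma:exchange}, and its sum of squares would be larger by $2(b_h-b_g)+2>0$. Thus at most one coordinate of $b$ lies strictly between $0$ and $p$. The sum of the coordinates is divisible by $p$, so in fact none does.

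Consequently, $b=p\one_B$ for a $k$-element set $B$, and
\[
L^{b-\one_B}=\prod_{j\in B}L_j^{p-1}.
\]
This polynomial has nonzero residue by Lemma~\ref{lemma:basis}, a contradiction.
\end{proof}

\section{Proof of the Nonvanishing Theorem}\label{section:proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvanishing}]
Write $a=(a_1,\ldots,a_n)$. If $n=k$, then $L^a$ divides $(L_1\cdots L_k)^{p-1}$, and the assertion follows from Lemma~\ref{lemma:basis}.

Let $n\ge k+1$. Increasing the exponents only strengthens the assertion. Since $pn\ge pk+1$, we may therefore assume that equality holds in \eqref{eq:exponents}, while still $a_j\le p-1$ for every $j$. If $a=0$, there is nothing to prove. Otherwise, choose $g$ with $a_g\ge1$, and set
\[
b=a+\one_{[n]}-e_g .
\]
Then $b$ is a weight, and $b_g=a_g<p$.

Suppose that $L^a\in\frob$. For every $k$-element set $B\subset[n]\setminus\{g\}$, we have $b-\one_B\ge a$ coordinatewise. Hence $L^{b-\one_B}\in\frob$, and its residue vanishes. By Lemma~\ref{lemma:ignore}, the weight $b$ is null. This contradicts Proposition~\ref{prop:nonull}.
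\end{proof}

The addition theorem now follows from the Euler--Jacobi formula.

\begin{proof}[Proof of Theorem~\ref{thm:CD}]
Let $a_j=p-\#A_j$. Then $0\le a_j\le p-1$, and by \eqref{eq:CD},
\[
\sum_j(a_j+1)=pn-\sum_j(\#A_j-1)\le pk+1 .
\]
By Theorem~\ref{thm:nonvanishing}, the homogeneous polynomial $L^a$ contains a monomial $x_1^{\gamma_1}\cdots x_k^{\gamma_k}$ with $\gamma_i\le p-1$ for every $i$ and with coefficient $c\ne0$. Define
\[
f(x)=\prod_{i=1}^kx_i^{p-1-\gamma_i}\cdot\prod_{j=1}^n\ \prod_{t\in\F_p\setminus A_j}\bigl(L_j(x)-t\bigr).
\]
The leading homogeneous part of the double product is $L^a$. Therefore $\deg f=(p-1)k$ and $\Res(f)=c$. By Proposition~\ref{prop:EJ}, there exists $x\in\F_p^k$ with $f(x)\ne0$. For this $x$, we have $L_j(x)\in A_j$ for every $j$.
\end{proof}

\section{Proof of the Billiard Theorem}\label{section:billiard}

A linear form with integer coefficients in $k$ variables defines a homomorphism $G^k\to G$ for every abelian group $G$. We first transfer Theorem~\ref{thm:CD} to tori. Only the case $s=1$ is needed for Theorem~\ref{thm:billiard}; the general case is used in Section~\ref{section:extensions}.

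\begin{lemma}\label{lemma:torus}
Let $L_1,\ldots,L_n$ be linear forms on $\R^k$ in general position, with integer coefficients. Let $s\ge1$, and let $A_1,\ldots,A_n\subset\T^s$ be nonempty compact sets with $\sum_j\lambda(A_j)\ge n-k$. Then there exists $x\in(\T^s)^k$ such that $L_j(x)\in A_j$ for every $j\in[n]$.
\end{lemma}

\begin{proof}
We may assume that not all of the sets equal $\T^s$. Fix $\eps>0$, and let $U_j$ be the open $\eps$-neighbourhood of $A_j$. If $A_j\ne\T^s$, then $U_j\ne A_j$ because $\T^s$ is connected, so $U_j\setminus A_j$ is a nonempty open set. Hence
\begin{equation}\label{eq:strict}
\sum_j\lambda(U_j)>n-k,
\end{equation}
and each $\lambda(U_j)$ is positive.

For a prime $p$, let $t=\lfloor p^{1/s}\rfloor$ and
\[
\theta_p=\frac1p\,(1,t,\ldots,t^{s-1})\in\T^s .
\]
This element has order $p$. If $\xi\in\Z^s$ is nonzero, then for all large $p$ the integer $\sum_i\xi_it^{i-1}$ is nonzero and has absolute value less than $p$. The character $\xi$ is then nontrivial on the subgroup generated by $\theta_p$. By Weyl's criterion, the uniform measures on these subgroups converge weakly to $\lambda$. Since $U_j$ is open, the sets
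\[
S_{j,p}=\{c\in\F_p: c\,\theta_p\in U_j\}
\]
satisfy $\liminf_{p\to\infty}\#S_{j,p}/p\ge\lambda(U_j)$.

By \eqref{eq:strict}, for all large $p$ the sets $S_{j,p}$ are nonempty and satisfy \eqref{eq:CD}. Moreover, a large prime divides none of the $k\times k$ minors of the coefficient matrix of the forms, so they remain in general position modulo $p$. Theorem~\ref{thm:CD} yields $c\in\F_p^k$ with $L_j(c)\in S_{j,p}$ for every $j$. The point $x_\eps=(c_1\theta_p,\ldots,c_k\theta_p)$ then satisfies $L_j(x_\eps)\in U_j$ for every $j$. Any limit point of $x_\eps$ as $\eps\to0$ has the required property.
\end{proof}

Next, we allow real coefficients.

\begin{proposition}\label{prop:flat}
Let $F\subset\R^n$ be a $k$-flat in general position, and let $A_1,\ldots,A_n\subset\T$ be nonempty compact sets with $\sum_j\lambda(A_j)\ge n-k$. Then the closure of the image of $F$ in $\T^n$ meets $A_1\times\cdots\times A_n$.
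\end{proposition}

\begin{proof}
After translating the sets $A_j$, we may assume that $y=0$ in \eqref{eq:flat}. Then $F$ is the column space of a real $n\times k$ matrix $M$ whose $k\times k$ minors are all nonzero. The closure $H$ of its image is a closed connected subgroup of $\T^n$. Hence $H$ is the image of a rational subspace $W\subset\R^n$ containing $F$.

Rational vectors are dense in $W$, and the nonvanishing of the minors is an open condition. We may therefore replace the columns of $M$ by nearby rational vectors of $W$, keeping all $k\times k$ minors nonzero. Clearing denominators gives an integer matrix $M'$ whose rows are in general position and whose columns lie in $W$. In particular, $M'\T^k\subset H$. By Lemma~\ref{lemma:torus} with $s=1$, the set $M'\T^k$ meets $A_1\times\cdots\times A_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:billiard}]
The function $\psi(t)=\varphi(2t)$ has period $1$ and defines a continuous, measure-preserving surjection $\T\to[0,1]$. Thus the sets $A_j=\psi^{-1}(C_j)$ are nonempty and compact, and $\lambda(A_j)=\lambda(C_j)$.

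Let $X$ be the image of the flat $\frac12F$ in $\T^n$. By Proposition~\ref{prop:flat}, the closure of $X$ contains a point $z\in A_1\times\cdots\times A_n$. Applying $\psi$ to each coordinate gives a continuous map that sends $X$ onto $\Pi(F)$. Therefore $(\psi(z_1),\ldots,\psi(z_n))$ belongs both to the closure of $\Pi(F)$ and to $C_1\times\cdots\times C_n$.
\end{proof}

\section{Extensions}\label{section:extensions}

We give two generalizations. In the first, the number of variables may exceed $k$. In the language of coding theory, it applies to every linear code over $\F_p$ with dual distance greater than $k$.

\begin{theorem}[Cauchy--Davenport theorem for $k$-wise independent forms]\label{thm:kwise}
Let $L_1,\ldots,L_n$ be linear forms on $\F_p^d$, any $k$ of which are linearly independent. If the nonempty sets $A_1,\ldots,A_n\subset\F_p$ satisfy \eqref{eq:CD}, then there exists $x\in\F_p^d$ such that $L_j(x)\in A_j$ for every $j\in[n]$.
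\end{theorem}

\begin{proof}
Let $K$ be the algebraic closure of $\F_p$. For each $k$-element set $B\subset[n]$, the determinant of the forms $(L_j\circ\tau)_{j\in B}$ is a nonzero polynomial in the entries of a linear map $\tau:K^k\to K^d$. Since $K$ is infinite, we can choose $\tau$ so that the forms $L_j\circ\tau$ are in general position.

Let $a_j=p-\#A_j$. If $L^a$ belonged to $(x_1^p,\ldots,x_d^p)$, then $L^a\circ\tau$ would belong to $\frob$, because $\frob$ contains the $p$th power of every linear form. This is excluded by Theorem~\ref{thm:nonvanishing}. Hence $L^a$ contains a monomial with all exponents at most $p-1$. The rest of the proof of Theorem~\ref{thm:CD} applies with $d$ variables in place of $k$.
\end{proof}

The second generalization replaces the circle by an arbitrary compact connected abelian group. For a single equation, that is, for $n-k=1$, it follows from Kneser's inequality \cite{Kneser}.

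\begin{theorem}[Kneser-type theorem for forms in general position]\label{thm:kneser}
Let $G$ be a compact connected abelian Hausdorff group, and let $L_1,\ldots,L_n$ be linear forms on $\R^k$ in general position, with integer coefficients. If $A_1,\ldots,A_n\subset G$ are nonempty compact sets with $\sum_j\lambda(A_j)\ge n-k$, then there exists $x\in G^k$ such that $L_j(x)\in A_j$ for every $j\in[n]$.
\end{theorem}

\begin{proof}
We may assume that $G$ is nontrivial. Since $G$ is connected, its dual group is torsion-free. Each nontrivial finitely generated subgroup $\Gamma$ of the dual therefore corresponds to a continuous surjective homomorphism $\pi_\Gamma:G\to\T^s$ for some $s\ge1$. The sets $\pi_\Gamma(A_j)$ are nonempty and compact, and $\lambda(\pi_\Gamma(A_j))\ge\lambda(A_j)$. By Lemma~\ref{lemma:torus} and the surjectivity of $\pi_\Gamma$, the closed set
\[
X_\Gamma=\{x\in G^k: L_j(x)\in A_j+\ker\pi_\Gamma\text{ for every }j\in[n]\}
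\]
is nonempty. As $X_{\Gamma+\Gamma'}\subset X_\Gamma\cap X_{\Gamma'}$, compactness gives a point $x$ lying in all of these sets.

For each $j$, the nonempty compact sets $(L_j(x)-A_j)\cap\ker\pi_\Gamma$ are directed in the same way, so they have a common point. Characters separate the points of $G$, so this point is $0$. Thus $L_j(x)\in A_j$.
\end{proof}

We do not know whether general position and \eqref{eq:exponents} can be replaced in Theorem~\ref{thm:nonvanishing} by the condition
\[
\sum_{j\in J}(a_j+1)\le p\cdot\rank\{L_j: j\in J\}\qquad\text{for every }J\subset[n].
\]
Such a statement would imply the conjecture of Alon, Linial and Meshulam \cite{ALM} that the union of any $p$ bases of $\F_p^r$ is an additive basis. Our argument does not give it, because Lemma~\ref{lemma:exchange} uses that every $k$ of the forms are a basis.

\section{Consequences}\label{section:consequences}

We begin with the statement that was our main goal.

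\begin{corollary}[Schoenberg's conjecture]\label{cor:schoenberg}
For all $1\le k\le n-1$, we have $\rho_{k,n}\le\frac12-\frac k{2n}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:billiard} with $C_j=[\frac k{2n},1-\frac k{2n}]$ for every $j$. If $\rho>\frac12-\frac k{2n}$, then the open cube $(\frac12-\rho,\frac12+\rho)^n$ contains $C_1\times\cdots\times C_n$. It thus meets the closure of $\Pi(F)$, and hence $\Pi(F)$ itself.
\end{proof}

The bound is attained for $k=1$ by the line $x_j=u+j/n$, and for $k=n-1$ by the hyperplane $\sum_jx_j=(n+1)/2$. We make no claim about equality for other values of $k$.

\medskip

The \emph{covering radius} of a convex body $Z\subset\R^r$ is the least $\mu>0$ for which $\mu Z+\Z^r=\R^r$. The next result is the form of the problem studied in \cite{HenzeMalikiosis}, with weights.

\begin{corollary}[Covering radius of lattice zonotopes]\label{cor:zonotope}
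Let $n>r\ge1$, and let $z_1,\ldots,z_n\in\Z^r$ be in general position. If $w_1,\ldots,w_n\in[0,1]$ and $\sum_jw_j\ge r$, then
\[
\sum_{j=1}^n[0,w_jz_j]+\Z^r=\R^r .
\]
In particular, the zonotope $\sum_j[0,z_j]$ has covering radius at most $r/n$.
\end{corollary}

\begin{proof}
Fix $y\in\R^r$, and let $F=\{x\in\R^n:\sum_jx_jz_j=y\}$. This is a flat of dimension $k=n-r$. A linear relation among the $z_j$ in which $k$ coefficients vanish involves at most $r$ vectors and is therefore trivial. Hence $F$ is in general position. Its direction space is rational, so its image in $\T^n$ is closed.

By Proposition~\ref{prop:flat}, there exist $x\in F$ and $m\in\Z^n$ such that $x_j-m_j\in[0,w_j]$ for every $j$. Then
\[
y=\sum_j(x_j-m_j)z_j+\sum_jm_jz_j,
\]
as required. The last assertion is the case $w_j=r/n$.
\end{proof}

The same proposition gives a covering theorem for periodic families of parallel planks. A volume count shows that the densities in such a covering add up to at least $1$. In general position, this improves to the dimension of the space.

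\begin{corollary}[Covering by periodic planks]\label{cor:planks}
Let $L_1,\ldots,L_n$ be linear forms on $\R^k$ in general position. For each $j$, let $E_j\subsetneq\R$ be a closed periodic set of density $\delta_j$, with an arbitrary period. If the sets $L_j^{-1}(E_j)$ cover $\R^k$, then $\sum_j\delta_j\ge k$.
\end{corollary}

\begin{proof}
After rescaling the forms, we may assume that all periods equal $1$, and regard each $E_j$ as a subset of $\T$. Suppose that $\sum_j\delta_j<k$. The sets $U_j=\T\setminus E_j$ are nonempty and open, and $\sum_j\lambda(U_j)>n-k$. Choose nonempty compact sets $A_j\subset U_j$ with $\sum_j\lambda(A_j)\ge n-k$.

By Proposition~\ref{prop:flat}, the open set $U_1\times\cdots\times U_n$ meets the closure of the image of $(L_1,\ldots,L_n)$ in $\T^n$, and hence the image itself. This gives an uncovered point.
\end{proof}

We now return to finite fields and state Theorem~\ref{thm:CD} in terms of sumsets.

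\begin{corollary}[Sumsets in general position]\label{cor:sumset}
Let $n>r\ge1$, and let $z_1,\ldots,z_n\in\F_p^r$ be in general position. If $A_1,\ldots,A_n\subset\F_p$ are nonempty and $\sum_j(\#A_j-1)\ge pr-1$, then
\[
A_1z_1+\cdots+A_nz_n=\F_p^r .
\]
\end{corollary}

\begin{proof}
The kernel $N$ of the surjection $x\mapsto\sum_jx_jz_j$ has dimension $n-r$. As in the proof of Corollary~\ref{cor:zonotope}, the coordinate functions are in general position on $N$. Given $y\in\F_p^r$, choose $x^0$ with $\sum_jx^0_jz_j=y$, and apply Theorem~\ref{thm:CD} on $N$ to the sets $A_j-x^0_j$.
\end{proof}

For $r=1$, intervals show that the bound $pr-1$ is best possible. For $r=2$ and odd $p$, take the vectors $(1,0),(0,1),(1,1),(1,-1)$ and the sets
\[
A_1=\F_p\setminus\{-1\},\qquad A_2=\F_p\setminus\{0\},\qquad A_3=A_4=\{0,1\}.
\]
Here $\sum_j(\#A_j-1)=2p-2$. A representation of $0$ would require $t_3,t_4\in\{0,1\}$ with $t_3+t_4\ne1$ and $t_3\ne t_4$, which is impossible. For arbitrary $r$, the bound cannot be lowered below $(p-1)r$: let $A_1$ miss one element, let $A_2=\cdots=A_r=\F_p$, and let the remaining sets be singletons.

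\medskip

Finally, Theorem~\ref{thm:nonvanishing} shows that the theorem of Wu and Yang \cite[Theorem~1.2]{WuYang} remains true in characteristic $p$ when no minor of the matrix vanishes and all exponents are less than $p$.

\begin{corollary}[Weighted permanents in positive characteristic]\label{cor:permanent}
Let $K$ be a field of characteristic $p$, and let $M\in K^{r\times d}$ be a matrix all of whose square submatrices are nonsingular. Let $q_1,\ldots,q_r$ and $c_1,\ldots,c_d$ belong to $\{0,\ldots,p-1\}$, and suppose that
\[
\sum_{j=1}^dc_j\ge\sum_{i=1}^r(q_i+1)-1 .
\]
Then $\prod_i(Mx)_i^{q_i}$ contains a monomial in which each $x_j$ has exponent at most $c_j$.
\end{corollary}

\begin{proof}
The assumption on $M$ says that the forms $x_1,\ldots,x_d,(Mx)_1,\ldots,(Mx)_r$ are in general position on $K^d$. Since
\[
\sum_j(p-c_j)+\sum_i(q_i+1)\le pd+1,
\]
Theorem~\ref{thm:nonvanishing} shows that
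\[
\prod_jx_j^{p-1-c_j}\cdot\prod_i(Mx)_i^{q_i}\notin(x_1^p,\ldots,x_d^p).
\]
This is equivalent to the assertion.
\end{proof}

\end{document}
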